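\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\af}{\mathfrak a}
\newcommand{\hf}{\mathfrak h}
\newcommand{\pf}{\mathfrak p}
\newcommand{\cf}{\mathfrak c}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bs}{\backslash}
\newcommand{\ov}{\overline}
\newcommand{\tX}{\widetilde X}
\newcommand{\eps}{\varepsilon}
\newcommand{\cu}{\mathrm{cus}}
\newcommand{\di}{\mathrm{dis}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\nc}{\mathrm{nc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
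\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSpin}{GSpin}

\begin{document}

\title[The remainder term in the Weyl law]{The remainder term in the Weyl law for cusp forms of arbitrary $K_\infty$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group over $\Q$, let $\Gamma$ be a torsion free congruence subgroup, and let $n$ be the dimension of the associated locally symmetric space. We prove that the cusp forms of any fixed $K_\infty$-type obey Weyl's law with remainder $O(\lambda^{(n-1)/2}/\log\lambda)$, which is B\'erard's bound for compact quotients. The only simple factors of $G$ that we exclude are $\SL(2)$ over $\Q$, for which the bound is false, and isotropic groups of exceptional type over number fields of degree below an absolute constant. In particular, the bound holds for every $\Q$-simple group once $n$ is large enough. No hypothesis on $L$-functions is made. For all groups of classical type we also improve the known bound for the residual spectrum.
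\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\Q$ and let $\Gamma\subset G(\Q)$ be a torsion free congruence subgroup. Write $G(\R)^1$ for the subgroup on which all rational characters have absolute value one, and fix a maximal compact subgroup $K_\infty$. Put $\tX=G(\R)^1/K_\infty$ and $X=\Gamma\bs\tX$. We assume that $n=\dim X\ge2$. An irreducible representation $(\nu,V_\nu)$ of $K_\infty$ gives a vector bundle $E_\nu\to X$ with Bochner--Laplace operator $\Delta_\nu\ge0$. Let $N_{\Gamma,\cu}(\lambda;\nu)$ and $N_{\Gamma,\res}(\lambda;\nu)$ be the numbers of eigenvalues $\le\lambda$ of $\Delta_\nu$ on the cuspidal and on the residual subspace. (Counting Casimir eigenvalues instead shifts $\lambda$ by a constant, which affects none of our statements.) The expected main term is
\[
W_\Gamma(\lambda;\nu)=\frac{\dim(\nu)\vol(X)}{(4\pi)^{n/2}\,\Gamma(\frac n2+1)}\,\lambda^{n/2}.
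\]
For compact $X$, the work of Avakumovi\'c and H\"ormander gives the remainder $O(\lambda^{(n-1)/2})$. Since the curvature is non-positive, the method of B\'erard \cite{Be} saves a further factor $\log\lambda$.

For non-compact $X$, Sarnak \cite{Sa} conjectured that $N_{\Gamma,\cu}\sim W_\Gamma$ and that $N_{\Gamma,\res}$ has smaller order. For $\SL(2)$ over $\Q$ this goes back to Selberg \cite{Se}, who found a second term of order $\lambda^{1/2}\log\lambda$. The cuspidal asymptotic was proved by Miller \cite{Mi} for $\SL(3,\Z)$ and trivial $\nu$, and by M\"uller \cite{Mu2} for $\SL(m)$. For split adjoint groups it is due to Lindenstrauss and Venkatesh \cite{LV} for trivial $\nu$, and to Maiti \cite{Ma} for all $\nu$.

Our starting point is the theorem of M\"uller \cite{Mu3}. It assumes property (L) of Finis and Lapid \cite{FL1}, a condition on the $L$-functions in the constant terms of Eisenstein series, and states that
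\[
N_{\Gamma,\cu}(\lambda;\nu)=W_\Gamma(\lambda;\nu)+o(\lambda^{n/2}),\qquad
N_{\Gamma,\res}(\lambda;\nu)\ll1+\lambda^{(n-1)/2}
\]
for every $\nu$. Property (L) is verified in \cite{FL1} for inner forms of $\GL(m)$, for quasi-split classical groups and for $G_2$.

In higher rank, remainder terms have been obtained for split groups over $\Q$ and trivial $\nu$. Lapid and M\"uller \cite{LM} reach H\"ormander's bound up to logarithms for $\SL(m)$. Finis and Matz \cite{FM} reach it for the split classical groups and $G_2$, outside types $A_1$ and $A_2$. For simply connected simple Chevalley groups, Finis and Lapid \cite{FL2} save a small power of $\lambda$.

To state our results, write the simply connected cover of the derived group of $G$ as $\prod_i\Res_{F_i/\Q}H_i$, where $H_i$ is absolutely almost simple over a number field $F_i$. We call the $H_i/F_i$ the \emph{factors} of $G$. A factor is called \emph{exceptional} if it is isotropic and of type ${}^3D_4$, ${}^6D_4$, $F_4$, $E_6$, $E_7$ or $E_8$.

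\begin{theo}\label{main}
There are absolute constants $d_0,\delta_0>0$ such that the following holds for all $G$, $\Gamma$ and $\nu$, as $\lambda\to\infty$.
\begin{enumerate}
\item Suppose that $[F_i:\Q]\ge d_0$ for every exceptional factor. If no factor is $\SL(2)/\Q$, then
\begin{equation}\label{eq-main}
N_{\Gamma,\cu}(\lambda;\nu)=W_\Gamma(\lambda;\nu)+O\Bigl(\frac{\lambda^{(n-1)/2}}{\log\lambda}\Bigr).
\end{equation}
If some factor is $\SL(2)/\Q$, the remainder is $O(\lambda^{(n-1)/2+\eps})$ for every $\eps>0$.
\item Without any assumption on $G$, the remainder is $O(\lambda^{n/2-\delta_0})$.
\end{enumerate}
\end{theo}

\begin{cor}\label{cor-main}
There is an absolute constant $n_0$ such that \eqref{eq-main} holds for every almost $\Q$-simple group with $n\ge n_0$, and for all $\Gamma$ and $\nu$.
\end{cor}

If $G$ has proper rational parabolic subgroups, let $u\ge1$ be the least dimension of their unipotent radicals. If it has none, there is no residual spectrum.

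\begin{theo}\label{main-res}
If $G$ has no exceptional factor, then for every $\eps>0$
\begin{equation}\label{eq-res}
N_{\Gamma,\res}(\lambda;\nu)\ll1+\lambda^{(n-1-u)/2+\eps}.
\end{equation}
\end{theo}

Thus all forms of the classical groups over all number fields are covered, including spin groups and unitary groups over division algebras. The conclusions of Theorem \ref{main}(1) and Theorem \ref{main-res} also hold under the hypothesis (L) of \cite{Mu3}; see Section \ref{sec-proof}. Selberg's second term shows that $\SL(2)/\Q$ must be excluded from \eqref{eq-main}.

We expect that the condition on the degree is unnecessary, but we have not been able to remove it, and we have not computed $d_0$. We prove no bound for $N_{\Gamma,\res}$ in the presence of exceptional factors.

The proof has three parts. In Sections \ref{sec-mfd} and \ref{sec-taub} we show that it is enough to know the cuspidal \emph{heat} trace with a good remainder. The amount by which this trace falls short of its local term is essentially the mass of the non-cuspidal spectrum on a large compact set. By positivity, this mass also controls the sharp counting function. Positivity is used in a related way in \cite{Mi,LV,FL2}.

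In Sections \ref{sec-eis}--\ref{sec-tf} we treat the classical types. Here we prove directly the two estimates for normalizing factors for which \cite{Mu3} needs property (L). The difficulty lies in the zeros and poles close to the imaginary axis. We pass to a larger classical group and induce from a Speh representation of length four. An unwanted pole then yields a square integrable form that is not unitary at an unramified place. The use of local unitarity to exclude poles is familiar from the work of Kim \cite{Ki}, and Eisenstein series induced from Speh representations are basic to \cite{Mo} and \cite{CFK}. The endoscopic classification is not used.

In Section \ref{sec-hecke} we treat groups of any type over fields of large degree. We amplify the non-cuspidal spectrum with the Hecke operators of Finis and Lapid \cite{FL2}, which rest on an idea of Lindenstrauss and Venkatesh. The new point is that the cost of the amplifier depends only on the root system, while the geometric side gains a fixed power at \emph{each} archimedean place. So the saving grows linearly with the degree, and eventually exceeds what \eqref{eq-main} requires.

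\section{Preliminaries}

As in \cite{Mu3}, the metric on $\tX$ comes from an invariant form on the Lie algebra. We take it to be the Killing form on the derived algebra. Let $o$ be the base point of $\tX$. Implied constants may depend on $G$, $\Gamma$, $\nu$ and $\eps$. Put
\[
\kappa_0=1\ \text{ if some factor of $G$ is $\SL(2)/\Q$},\qquad \kappa_0=2\ \text{ otherwise}.
\]
Note that $u\ge\kappa_0$.

Let $P_0$ be a minimal rational parabolic subgroup, and let $A_0\subset G(\R)^1$ be its split component, of dimension $r$. Let $m_\alpha$ be the multiplicity of the root $\alpha$ of $A_0$, and put $2\rho=\sum_{\alpha>0}m_\alpha\alpha$. By reduction theory \cite{Bo}, $X$ is covered by finitely many translates $g_j\mathfrak S$, $g_j\in G(\Q)$, of a Siegel set
\[
\mathfrak S=\{pa\cdot o\colon p\in\omega,\ a\in A_0,\ a^\alpha\ge c_0\text{ for }\alpha>0\},\qquad \omega\subset P_0(\R)^1\text{ compact}.
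\]
On $\mathfrak S$ the elements $a^{-1}pa$ are bounded, and the measure is $a^{-2\rho}\,dp\,da$. The distance in $X$ from $o$ to $g_jpa\cdot o$ is comparable to $|\log a|$ up to an additive constant (see \cite{Le} for a sharper statement). For $L\ge1$ let $X(L)\subset X$ be the ball of radius $L$ about $o$. Then $\vol(X\setminus X(L))\ll e^{-cL}$ for some $c>0$.

Let $H_t^\nu(x,y)$ be the heat kernel of $\Delta_\nu$ on $\tX$, and put $h_t^\nu(1)=\tr H^\nu_t(o,o)$. We have $h_t^\nu(1)\asymp t^{-n/2}$ for $0<t\le1$. Kato's inequality and comparison with Euclidean space give
\begin{equation}\label{heat}
\|H_t^\nu(x,y)\|\le(4\pi t)^{-n/2}e^{-\dist(x,y)^2/4t}.
\end{equation}

Fix an even Schwartz function $\varrho\ge0$ of integral one whose Fourier transform is supported in $[-1,1]$. Put $\varrho_R(v)=R\varrho(Rv)$ and $f_{T,R}=\mathbf 1_{[-T,T]}*\varrho_R$. Let $k_{T,R}$ be the kernel of $f_{T,R}(\sqrt{\Delta_\nu})$ on $\tX$. By finite propagation speed it vanishes for $\dist(x,y)>R$. Put $c_n=(4\pi)^{-n/2}\Gamma(\frac n2+1)^{-1}$.

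\begin{lem}\label{lem-wave}
There is $C>0$ such that for $1\le R\le\log T$
\begin{align*}
\tr k_{T,R}(x,x)&=c_n\dim(\nu)T^n+O(e^{CR}T^{n-3/2}),\\
\|k_{T,R}(x,y)\|&\ll e^{CR}T^n(1+T\dist(x,y))^{-3/2}.
\end{align*}
\end{lem}

\begin{proof}
We use the Hadamard parametrix for the wave equation, as in \cite{Be}. Let $f=f_{T,R}$ and $f_j=(-\frac1{2v}\frac{d}{dv})^jf$. For a fixed large $J$ and $|z|=\dist(x,y)\le R$, the parametrix gives
\[
k_{T,R}(x,y)=\sum_{j=0}^JU_j(x,y)\,(2\pi)^{-n}\int_{\R^n}e^{i\langle z,\xi\rangle}f_j(|\xi|)\,d\xi+O(e^{CR}\|\hat f\|_1),
\]
where $U_0(x,x)=\mathrm{Id}$ and $\|U_j\|\ll e^{CR}$. The exponential bounds are obtained as in the scalar case. In normal coordinates and a radially parallel frame, the coefficients of $\Delta_\nu$ and all their derivatives grow at most exponentially. The transport equations pass this on to the $U_j$, and the energy estimate passes it on to the remainder.

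We have $\|\hat f\|_1\ll\log T$. Since $f'(v)=\varrho_R(v+T)-\varrho_R(v-T)$, we also have
\[
f_j'(v)\ll_NR^{j+1}T^{-j}(1+|v-T|)^{-N},\qquad v\ge0.
\]
Write $f_j(|\xi|)=-\int_0^\infty f_j'(v)\mathbf 1_{|\xi|\le v}\,dv$. The Fourier transform of the ball of radius $v$ is $O(v^n(1+v|z|)^{-(n+1)/2})$, and $n\ge2$. So the $j$-th integral is $O(R^{j+1}T^{n-j}(1+T|z|)^{-3/2})$. This proves the second bound.

Let $z=0$. As $\varrho$ is even, the term $j=0$ equals $c_nT^n+O(T^{n-2})$. The term $j=1$ is $\ll\int_0^\infty|f'(v)|v^{n-2}dv\ll T^{n-2}$. The terms with $j\ge2$ were bounded above.
\end{proof}

\section{Arithmetic manifolds}\label{sec-mfd}

In this section $\Gamma$ is any torsion free arithmetic subgroup.

\begin{lem}\label{lem-count}
For $R>0$, $y\in\tX$ and $x=g_jpa\cdot o\in g_j\mathfrak S$ we have
\begin{equation}\label{count1}
\#\{\gamma\in\Gamma\colon\dist(\gamma x,y)\le R\}\ll e^{CR}a^{2\rho}.
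\end{equation}
Moreover, for all $R>0$ and $L\ge1$,
\begin{equation}\label{count2}
\int_{X(L)}\#\{\gamma\ne1\colon\dist(x,\gamma x)\le R\}\,dx\ll R^{\kappa_0}e^{CR}L^r.
\end{equation}
\end{lem}

\begin{proof}
Let $\Gamma'$ be a neat normal subgroup of index $m$. If $\gamma\ne1$, then $1\neq\gamma^m\in\Gamma'$. Hence the integrand in \eqref{count2} is at most $2m$ times the integrand for $\Gamma'$ and $2mR$. So we may assume that $\Gamma$ is neat. After conjugating $\Gamma$ we may also assume that $g_j=1$.

Embed $G$ in $\GL(N)$ over $\Q$, and choose a scalar product for which $K_\infty$ is orthogonal. Let $R\le R_0$ with $R_0$ small, and suppose that $\dist(x,\gamma x)\le R$. Then $g=(pa)^{-1}\gamma pa$ has singular values $e^{O(R)}$. The eigenvalues of $\gamma$ are thus algebraic integers of degree at most $N$, all of whose conjugates have modulus $e^{O(R)}$. For small $R_0$ they are roots of unity, so $\gamma$ is unipotent. Since $\tr g=N$ and $\det g=1$, the Hilbert--Schmidt norm satisfies
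\[
\|g-1\|^2=\tr(g^*g)-N=O(R^2).
\]
Therefore $\Ad(a)^{-1}\log\gamma=O(R)$. Now $\log\gamma$ lies in a fixed lattice, which we may take to be graded by the weights of $A_0$. Its component of weight $\alpha$ is $O(Ra^\alpha)$, and so it vanishes unless $\alpha>0$. Thus the number of these $\gamma$ is
\[
\ll\prod_{\alpha>0}(1+Ra^\alpha)^{m_\alpha}=a^{2\rho}\prod_{\alpha>0}(a^{-\alpha}+R)^{m_\alpha}.
\]
A ball of any radius $R$ is covered by $O(e^{CR})$ balls of radius $R_0/2$. This gives \eqref{count1}, and also \eqref{count2} for $R\ge R_0$.

Let $R\le R_0$. It remains to show that the last product is $O(R^{\kappa_0})$ whenever some $\gamma\ne1$ occurs. In that case $a^{-\beta}\ll R$ for some $\beta>0$. Hence $a^{-\theta}\ll R$, where $\theta$ is the highest root of the irreducible component containing $\beta$. All factors of the product are bounded, and the factor of $\theta$ is $O(R^{m_\theta})$. If $\theta=\alpha+\alpha'$ with positive roots $\alpha,\alpha'$, we gain in addition
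\[
(a^{-\alpha}+R)(a^{-\alpha'}+R)\ll R.
\]
Here $\alpha=\alpha'$ is allowed, because then $m_\alpha\ge2$. In the only remaining case the component has type $A_1$ and $m_\theta=1$. It then belongs to a factor $\SL(2)/\Q$.
\end{proof}

Let $K_t(x)$ be the trace of the heat kernel of $X$ at $(x,x)$. Write $K_t=K_t^{\cu}+K_t^{\nc}$, according to the decomposition of $L^2(X,E_\nu)$ into the cusp forms and their orthogonal complement. Both summands are non-negative. In the same way, the spectral projection of $\Delta_\nu$ for $[0,T^2]$ gives functions $e(x,T)=e^{\cu}(x,T)+e^{\nc}(x,T)$. By \eqref{heat} and \eqref{count2},
\begin{equation}\label{local-heat}
\int_{X(L)}|K_t(x)-h_t^\nu(1)|\,dx\ll t^{-(n-\kappa_0)/2}L^r,\qquad 0<t\le1.
\end{equation}
By Donnelly \cite{Do}, $N_{\Gamma,\cu}(\lambda;\nu)\ll1+\lambda^{n/2}$. The supremum of an $L^2$-normalized cuspidal eigensection is polynomially bounded in its eigenvalue (cf.\ \cite[I.2]{MW}). Hence
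\begin{equation}\label{tail}
\int_{X\setminus X(L)}\bigl(K_t^{\cu}(x)+h_t^\nu(1)\bigr)dx\ll1\qquad\text{if }L=A\log(2/t),
\end{equation}
for every sufficiently large constant $A$. Define the \emph{defect} $\delta_\Gamma(t,\nu)$ by
\[
\Tr\bigl(e^{-t\Delta_\nu}|L^2_{\cu}\bigr)=\vol(X)h_t^\nu(1)\bigl(1-\delta_\Gamma(t,\nu)\bigr).
\]
From \eqref{local-heat} and \eqref{tail} we get, for such $L$,
\begin{equation}\label{defect}
\vol(X)h_t^\nu(1)\,\delta_\Gamma(t,\nu)=\int_{X(L)}K_t^{\nc}(x)\,dx+O(t^{-(n-\kappa_0)/2-\eps}).
\end{equation}
In particular, we always have the lower bound
\begin{equation}\label{lower}
\delta_\Gamma(t,\nu)\ge-O(t^{\kappa_0/2-\eps}).
\end{equation}

\section{From the heat trace to the counting function}\label{sec-taub}

Let $0<\kappa\le\kappa_0$. We say that $G$ has property $(H_\kappa)$ if
\[
\delta_\Gamma(t,\nu)=O(t^{\kappa/2-\eps}),\qquad 0<t\le1,
\]
for all torsion free congruence subgroups $\Gamma$, all $\nu$ and all $\eps>0$. We say that $G$ has property $(R)$ if \eqref{eq-res} holds for all such $\Gamma$, $\nu$ and $\eps$.

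\begin{prop}\label{prop-taub}
If $G$ has property $(H_\kappa)$, then
\[
N_{\Gamma,\cu}(T^2;\nu)=W_\Gamma(T^2;\nu)+O\bigl(T^{n-1}/\log T+T^{n-\kappa+\eps}\bigr).
\]
\end{prop}

\begin{proof}
Let $T$ be large and let $0<\eps<1/4$. Put $t=T^{-2}$, $L=A\log(2/t)$ and $R=\eta\log T$, where $\eta>0$ is small in terms of $\eps$. The function $N(v)=\int_{X(L)}e(x,v)\,dx$ is non-decreasing, and $N(v)\ll(1+v)^nL^r$ by \eqref{local-heat}.

The kernel of $f_{U,R}(\sqrt{\Delta_\nu})$ on $X$ is the sum of the $\Gamma$-translates of $k_{U,R}$. We apply Lemma \ref{lem-wave}, and we bound the terms $\gamma\ne1$ by \eqref{count2} in dyadic ranges of the distance. For $T/3\le U\le3T$ this gives
\begin{equation}\label{smooth}
\int f_{U,R}\,dN=W_\Gamma(U^2;\nu)+O(E),\qquad E=T^{n-\min(\kappa_0,3/2)+\eps}.
\end{equation}
The function $f_{U+2/R,R}-f_{U-1/R,R}$ is non-negative, and it is $\gg1$ on $[U,U+1/R]$. So for $T/2\le U\le2T$ the measure $dN$ gives this interval mass $O(T^{n-1}/R+E)$. Also
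\[
|f_{T,R}(v)-\mathbf 1_{[0,T]}(v)|\ll_m(1+R|v-T|)^{-m},\qquad v\ge0,
\]
for every $m$. Hence \eqref{smooth} yields $N(T)=W_\Gamma(T^2;\nu)+O(T^{n-1}/R+E)$.

Finally, $e^{\cu}(x,T)\ll K_t^{\cu}(x)$ and $e^{\nc}(x,T)\ll K_t^{\nc}(x)$. By \eqref{tail} and \eqref{defect},
\[
N(T)-N_{\Gamma,\cu}(T^2;\nu)=\int_{X(L)}e^{\nc}(x,T)\,dx+O(1)\ll T^{n-\kappa+\eps}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem-red}
Let $0<\kappa\le\kappa_0$.
\begin{enumerate}
\item If $\Res_{F_i/\Q}H_i$ has property $(H_\kappa)$ for every isotropic factor, then so has $G$.
\item If the derived group $G'$ of $G$ is simply connected and $G$ has property $(H_\kappa)$, then so has $G'$.
\end{enumerate}
Both statements also hold for property $(R)$.
\end{lem}

\begin{proof}
Let $\Gamma'\subset\Gamma$ have finite index. Pull-back preserves the cuspidal subspace and its orthogonal complement. So $K^{\nc}_{t,\Gamma}\le[\Gamma:\Gamma']K^{\nc}_{t,\Gamma'}$ and $N_{\Gamma,\res}\le N_{\Gamma',\res}$. By \eqref{defect}, each of our two bounds passes from $\Gamma'$ to $\Gamma$.

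For a product of lattices and an outer tensor product of $K_\infty$-types, $1-\delta$ is the product of the corresponding quantities. For a compact quotient, $\delta=O(t^m)$ for all $m$. The residual space of a product is spanned by products of discrete eigensections, at least one of which is residual.

Let $Z$ be the connected center of $G$. Under the isogeny $Z\times\prod_i\Res_{F_i/\Q}H_i\to G$, a suitable product of neat congruence subgroups maps isomorphically onto a subgroup of finite index in $\Gamma$. The bundle $E_\nu$ pulls back to a sum of outer tensor products. Together with Donnelly's bound, these remarks prove (1).

For (2), let $\Gamma\subset G'(\Q)$ be given. Choose a neat congruence subgroup $\Gamma_0\subset G(\Q)$ with $\Gamma'=\Gamma_0\cap G'\subset\Gamma$, and put $\Gamma_Z=\Gamma_0\cap Z$. The image of $\Gamma_Z$ in the torus $G/G'$ is arithmetic, and hence a congruence subgroup by Chevalley's theorem \cite{Ch}. Its preimage in $\Gamma_0$ is $\Gamma_Z\times\Gamma'$, which is therefore a congruence subgroup of $G(\Q)$.

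Every $K_\infty$-type of $G'$ occurs in the restriction of some $K_\infty$-type of $G$. By \eqref{lower}, the bound for the defect of the latter implies the same bound for each constituent. As the quotient by $\Gamma_Z$ is compact, the bound for $\delta_{\Gamma'}$ follows. For $(R)$ we use the inequality $N_{\Gamma',\res}(\lambda)N_{\Gamma_Z}(\lambda)\le N_{\Gamma_Z\times\Gamma',\res}(2\lambda)$ and Weyl's law for the flat torus.
\end{proof}

\section{Eisenstein series and intertwining operators}\label{sec-eis}

In Sections \ref{sec-eis}--\ref{sec-tf}, $G$ is a reductive group over a number field $F$ with adele ring $\A$. For a Levi subgroup $M$, let $\Pi_{\di}(M(\A))$ be the discrete spectrum of $L^2(A_MM(F)\bs M(\A))$, and let $\Sigma_M$ be the set of reduced roots. Let $\lambda_\pi$ be the Casimir eigenvalue of $\pi_\infty$.

By a \emph{family} we mean a set of $\pi\in\Pi_{\di}(M(\A))$ that all have non-zero vectors fixed by one open compact subgroup of $M(\A_f)$, and all contain a type of $K_\infty\cap M(F_\infty)$ from one finite set. All estimates below are uniform in $\pi$ within a family. Put
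\[
\cf_\pi(t)=2+|t|+|\lambda_\pi|,\qquad \ell_\pi(t)=\log\cf_\pi(t),\qquad t\in\R.
\]
A subset or multiset of $\C$ depending on $\pi$ is \emph{sparse} if it has $O(1)$ points in every disc of radius one. We fix a finite set $S$ of places, containing the archimedean ones, outside which all groups and representations in question are unramified. Induced vectors are always taken to be unramified outside $S$.

\subsection{Operators of rank one}
Let $M$ be maximal, and let $P=MN$ and $\ov P=M\ov N$ be the two parabolic subgroups with Levi component $M$. Let $s=\sigma+it$ be a linear coordinate on $(\af_M^G)^*_\C$ in which the chamber of $P$ is $\sigma>0$. Its scaling is immaterial for our estimates. The global intertwining operator factors as
\begin{equation}\label{factor}
M_{\ov P|P}(\pi,s)=c(\pi,s)\bigotimes_{v\in S}J_{\ov P|P}(\pi_v,s).
\end{equation}
Here $c(\pi,s)$ is the meromorphic continuation of the Euler product given by the Gindikin--Karpelevich formula. For a general $M$ and $\alpha\in\Sigma_M$, we write $c_\alpha(\pi,s)$ for the function attached to $M$ as a maximal Levi subgroup of $M_\alpha$. We use the following known facts.

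\smallskip
(E1) There is $R>0$ such that for $\sigma\ge R$ the intertwining integral converges and $\log c(\pi,s)=O(1)$.

(E2) The global normalizing factor is $n(\pi,s)=c(\pi,s)\prod_{v\in S}n_v(\pi_v,s)$, and it satisfies $n(\pi,s)\ov{n(\pi,-\bar s)}=1$. For finite $v$, $n_v$ is a rational function of bounded degree in $q_v^{-s}$. For infinite $v$, it is a constant times a product of boundedly many quotients $\Gamma_\R(js+a)/\Gamma_\R(js+a+1)$, with $j$ in a fixed finite set \cite[\S3]{FL1}. Consequently $n_v$ has a sparse divisor, and on all of $\C$
\begin{equation}\label{loc-logder}
\frac{n_v'}{n_v}(s)=\sum_{|\rho-s|\le1}\frac{\ord_\rho n_v}{s-\rho}+O(1).
\end{equation}

(E3) The poles of $J_{\ov P|P}(\pi_v,s)$ lie in a sparse set. See \cite[Theorem 2.2.2]{Sh} and \cite[Appendix]{MS}.

(E4) If $\pi$ is cuspidal, then $\|M_{\ov P|P}(\pi,s)\|\ll1+\sigma/|t|$ for $0<\sigma\le R+1$. In particular, the poles with $\sigma>0$ are real and simple. This is the usual consequence of the Maass--Selberg relation \cite[IV.3]{MW}. Indeed, for a fixed truncation parameter $T$, the positivity of the norm of the truncated Eisenstein series shows that $y=e^{-2\sigma T}\|M_{\ov P|P}(\pi,s)\|$ satisfies $y^2\le1+2\sigma y/|t|$.

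\smallskip
In the next lemma $M$ need not be maximal, and the archimedean places are treated as a single place.

\begin{lem}\label{lem-cell}
Let $v\in S$. For every $\lambda_0$ there is a matrix coefficient of $J_{\ov P|P}(\pi_v,\lambda)$, formed with smooth sections depending holomorphically on $\lambda$, which is entire and does not vanish at $\lambda_0$. If $\Re\lambda$ is bounded, then $\|J_{\ov P|P}(\pi_v,\lambda)\|\gg\cf_\pi(|\lambda|)^{-A}$ for a constant $A$.
\end{lem}

\begin{proof}
Let $v=\infty$, and let $w$ be a unit vector in one of the given types. For $Y$ in the Lie algebra of $M$ we have $\|\pi_v(Y)w\|\ll\|Y\|(1+|\lambda_\pi|)^{1/2}$. Let $\varphi$ on $\ov N$ and $\varphi'$ on $N$ be smooth functions with values in $[0,1]$, supported in the ball of radius $\epsilon$ and equal to $1$ on the ball of radius $\epsilon/2$. Let $f_\lambda$ be the section supported on $P\ov N$ with $f_\lambda(\bar n)=\varphi(\bar n)w$. Define a section supported on $\ov PN$ in the same way from $\varphi'$. The resulting matrix coefficient is
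\[
\int_N\int_{\ov N}\langle f_\lambda(\bar nn),w\rangle\,\varphi'(n)\,d\bar n\,dn.
\]
On the support of the integrand, $\bar n$ is within $O(\epsilon)$ of $1$. So the integral is entire in $\lambda$. Moreover $\bar nn=n_1m\bar n_1$ with $m$ within $O(\epsilon)$ of $1$.

Let $\epsilon$ be a small multiple of $\cf_\pi(|\lambda_0|)^{-1}$. At $\lambda_0$ the real part of the integrand is then at least $\frac12\varphi(\bar n_1)\varphi'(n)$, so the integral is $\gg\epsilon^{2\dim N}$. For bounded $\Re\lambda_0$ both sections have norm $O(1)$. For finite $v$ the same argument applies, with $w$ fixed by the given open subgroup and with $\epsilon$ fixed.
\end{proof}

For $M$ maximal and $\pi$ cuspidal, (E4) and the lemma give
\begin{equation}\label{upper}
|c(\pi,s)|\ll\cf_\pi(t)^A(1+\sigma/|t|),\qquad 0<\sigma\le R+1.
\end{equation}

\subsection{Classical groups}
Let $D$ be a division algebra with center $E$, equipped with an involution whose fixed field in $E$ is $F$. Let $V$ be a non-degenerate hermitian or skew-hermitian space over $D$. If $V$ is of unitary or symplectic type, let $G(V)$ be its isometry group. If $V$ is of orthogonal type, let $G(V)=\GSpin(V)$, a central extension of $\SO(V)$ by $\mathbb G_m$. We call the groups $G(V)$, and the general linear groups over division algebras, \emph{standard}. Every simply connected absolutely almost simple group of type $A$, $B$, $C$ or non-trialitarian $D$ is the derived group of a standard group.

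Let $\mathbb H$ be the hyperbolic plane over $D$. The Levi subgroups of $G(V)$ are products of groups $\GL_k(D)$ and one group $G(V_0)$. In the orthogonal case this holds because the central extension splits over $\GL_k(D)$, whose derived group is simply connected with quotient $\mathbb G_m$. Up to common direct factors, a pair $M\subset M_\alpha$ in a standard group is therefore of one of two kinds:
\[
\text{(I)}\ \ \GL_k(D)\times\GL_{k'}(D)\subset\GL_{k+k'}(D),\qquad
\text{(II)}\ \ \GL_k(D)\times G(V_0)\subset G(V_0\oplus\mathbb H^k).
\]
In case (I), $c(\pi,s)$ is a quotient of partial Rankin--Selberg $L$-functions. By \cite[(2.12) and Theorem 3.11]{FL1} (see also \cite[\S5]{Mu3}) we have, for every fixed $R_1$,
\begin{equation}\label{divisor}
\sum_{|\Re\rho|\le R_1,\ |\Im\rho-t|\le1}|\ord_\rho c(\pi,\cdot)|\ll\ell_\pi(t).
\end{equation}
Our aim is to prove this in case (II). We need two classification results.

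\smallskip
(C1) \emph{The discrete spectrum of $\GL_m(D)$} \cite{BR}. A cuspidal representation $\tau$ of $\GL_k(D)$ corresponds to the Speh representation of some length $l\ge1$ built from a cuspidal representation $\tau_0$ of a split general linear group. Here $l$ divides the degree of $D$. For $z>0$, a discrete representation of $\GL_{2k}(D)$ with cuspidal support $\tau|\Nrd|^{z/2}\otimes\tau|\Nrd|^{-z/2}$ exists only if $z=l$.

Hence the global operator attached to $\tau\otimes\tau$ is holomorphic at $z=2l$ and $z=3l$, and has at most a simple pole at $z=l$. Its Euler product is
\[
a(z)=\prod_{j=0}^{l-1}\frac{L^S(z-j,\tau_0\times\tau_0^\vee)}{L^S(z+1+j,\tau_0\times\tau_0^\vee)}.
\]
By \cite{JS}, $a$ has a simple pole at $l$, and it is finite and non-zero at $2l$ and $3l$.

(C2) \emph{The unramified unitary dual} \cite{Ta,BM,MT}. Consider an irreducible unramified unitary representation of a split general linear, symplectic or special orthogonal group over $F_v$. Write the eigenvalues of its Satake parameter, in the standard representation of the dual group, as $q_v^{-z}$. Here $z$ runs over a multiset $\cZ\subset\C/\frac{2\pi i}{\log q_v}\Z$. Then $\cZ$ is a disjoint union of progressions
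\[
\{z_0-\tfrac{m-1}2,\ z_0-\tfrac{m-3}2,\ \dots,\ z_0+\tfrac{m-1}2\}\qquad\text{with }|\Re z_0|<1.
\]

\smallskip
Now consider case (II). Let $\pi=\tau\otimes\pi_0$ be cuspidal, use the coordinate $s\mapsto\tau|\Nrd|^s\otimes\pi_0$, and write $c(s)=c(\pi,s)$. Put
\[
G'=G(V_0\oplus\mathbb H^{4k}),\qquad M'=\GL_k(D)^4\times G(V_0).
\]
In the orthogonal case we use a splitting over $\GL_{4k}(D)$ that restricts to the given one on each block. For $\lambda=(s_1,\dots,s_4)$ consider the cuspidal datum $\bigotimes_i\tau|\Nrd|^{s_i}\otimes\pi_0$ on $M'$. Up to positive multiples, the roots of the standard parabolic subgroup $P$ with Levi component $M'$ are $e_i-e_j$ and $e_i+e_j$ for $i<j$, and $e_i$. The corresponding Euler products are $a(s_i-s_j)$, $b(s_i+s_j)$ and $c(s_i)$. The function $b$ belongs to case (I), so it satisfies \eqref{divisor}. We restrict to the line
\[
\lambda(s)=(s+3l,\ s+2l,\ s+l,\ s),
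\]
and on this line we put
\[
\Phi(s)=c(s)\cdot\prod_{i=1}^3c(s_i)\prod_{i<j}b(s_i+s_j).
\]
We call the nine factors other than $c(s)$ the \emph{shifted factors}.

\begin{prop}\label{prop-key}
The poles of $\Phi$ in $\Re s>-1/2$ have order at most $10$. Outside a sparse set, each of them is a pole of a shifted factor.
\end{prop}

\begin{proof}
Let $E(\phi,\lambda)$ be the cuspidal Eisenstein series on $G'$ attached to our datum. Its cuspidal constant terms are made up of Weyl conjugates of the terms $M_{P'|P}(\lambda)\phi$, where $P'$ runs over the parabolic subgroups with Levi component $M'$. Its singularities are those of these terms \cite[II.1.7, IV.1]{MW}. The operator $M_{P'|P}$ is a product of rank one operators, one for each root that is positive for $P$ and negative for $P'$.

Let $p(\lambda)=\prod_{i=1}^3(s_i-s_{i+1}-l)$. By (C1), no singular hyperplane of $pM_{P'|P}$ or of $pE$ contains the line $\lambda(s)$. Let $M^*_{P'}(s)$ and $E^*(\phi,s)$ be their restrictions to this line. Fix $s_0$ with $\Re s_0>-1/2$.

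\emph{The terms $P'\ne\ov P$.} We have $M^*_{P'}=0$ unless all three roots $e_i-e_{i+1}$ are negative for $P'$. If $e_4$ is negative as well, then $P'=\ov P$. So for $P'\ne\ov P$, the poles of $M^*_{P'}$ come only from the nine roots that belong to the shifted factors. At $s_0$ the arguments of these nine operators have positive real part, because $l\ge1$. Let $q\ge0$ be the largest order of a pole of these $M_{P'}^*$ at $s_0$. By (E4), $q\le9$. By \eqref{factor} and (E3), $q=0$ unless $s_0$ is a pole of a shifted factor or lies in a sparse set.

\emph{The term $\ov P$.} On the line, $p(\lambda)\prod_{i<j}a(s_i-s_j)$ is a non-zero constant. So $M^*_{\ov P}(s)$ is a non-zero constant multiple of $\Phi(s)\bigotimes_{v\in S}J_{\ov P|P}(\lambda(s))$. By Lemma \ref{lem-cell}, the local operators do not vanish at $s_0$. They are continuous on smooth vectors, so they do not vanish on the dense space of $K$-finite vectors either.

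Suppose now that $\Phi$ has a pole of order greater than $q$ at $s_0$. Then there is a $K$-finite $\phi$ for which $M^*_{\ov P}(s)\phi$ has a pole of order $q'>q$, with $q'$ at least the order of the pole of $\Phi$. It suffices to show that $q'=q+1$ and that $s_0$ lies in a sparse set.

Let $E_j$ be the coefficient of $(s-s_0)^{-j}$ in $E^*(\phi,s)$. The leading coefficient is $E_{q'}\ne0$. For $j>q$, the only cuspidal exponent of $E_j$, up to conjugacy, is $\lambda(s_0)$ along $\ov P$. All the sums $s_1+\dots+s_i$ have positive real part at $s_0$. Thus $\Re\lambda(s_0)$ is a combination of the simple roots of $\ov P$ with strictly negative coefficients. By Langlands' criterion \cite[I.4.11]{MW}, $E_j$ is square integrable for $j>q$.

The Casimir operator $\Omega$ acts on $E^*(\phi,s)$ by a scalar $\chi(s)=\beta_0+\beta_1\sum_is_i^2$ with $\beta_1>0$. Hence $\chi'(s_0)\ne0$, and
\[
(\Omega-\chi(s_0))E_{q'}=0,\qquad(\Omega-\chi(s_0))E_{q'-1}=\chi'(s_0)E_{q'}.
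\]
Since $\Omega$ is symmetric on square integrable automorphic forms, $E_{q'-1}$ cannot be square integrable. Therefore $q'=q+1$.

Fix a place $v\notin S$ at which $G'$ is split. The square integrable form $E_{q'}$ is an eigenfunction of the spherical Hecke algebra at $v$. So the unramified constituent at $v$ of the representation induced at $\lambda(s_0)$ is unitary. In the orthogonal case we twist it by a unitary unramified character, independent of $s_0$, so that it descends to the special orthogonal group. Its multiset $\cZ$ is the union of
\[
\cZ^+=\{s_i+y\},\qquad \cZ^-=\{-s_i-y'\},\qquad \cZ^0.
\]
Here $1\le i\le4$, and $y$, $y'$ and the elements of $\cZ^0$ run over multisets of bounded size that depend only on $\pi$. We have $\sum\Re y=0$, since $\tau$ has unitary central character.

Outside a sparse set of $s_0$, no element of $\cZ^+$ is congruent modulo $\Z$ to an element of $\cZ^-\cup\cZ^0$. For such $s_0$, the multiset $\cZ^+$ is itself a union of progressions as in (C2), so the mean of its real parts is less than $1$. But this mean equals $\Re s_0+3l/2>1$. Hence $s_0$ lies in the sparse set.
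\end{proof}

\section{Normalizing factors}

\begin{prop}\label{prop-c}
Let $G$ be standard, let $\alpha\in\Sigma_M$, and let $\pi$ run over a family of cuspidal representations of $M(\A)$. Then $c=c_\alpha(\pi,\cdot)$ satisfies \eqref{divisor}. Moreover,
\begin{equation}\label{var}
\int_t^{t+1}\Bigl|\Re\frac{c'}{c}(\sigma+iy)\Bigr|\,dy\ll\ell_\pi(t),\qquad|\sigma|\le R_1.
\end{equation}
\end{prop}

\begin{proof}
Write $\ell=\ell_\pi$. By \eqref{upper}, the poles of $c$ with $\Re s>0$ are real and simple. For $x\ge0$ let $p(x)$ be the number of poles $\rho>x$. Let $Z(x,t)$ be the number of zeros and poles with $\Re\rho>x$ and $|\Im\rho-t|\le1$. Both numbers vanish for $x\ge R$.

\emph{Step 1.} For $0\le x\le R$ put
\[
g_x(s)=c(s)\,\frac{s-x}{s-x+1}\,(s+\cf_\pi(0))^{-A}\prod_{\text{poles }\rho>x}\frac{s-\rho}{s+\rho-2x}.
\]
This function is holomorphic for $\Re s>x$. By \eqref{upper} and (E1) it is $O(1+|s-x|/|\Im s|)$ there. We apply the sub-mean value inequality for $\log|g_x|$ on the circle of radius $\frac12(\Re s-x)$ about $s$. It shows that $g_x=O(1)$ on the whole half-plane. On the other hand, (E1) gives
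\[
-\log|g_x(R+1+it)|\le O(\ell(t)+p(x)).
\]
The Poisson--Jensen inequality for bounded holomorphic functions on a half-plane now yields
\begin{equation}\label{jensen}
Z(x+\tfrac18,t)\ll\ell(t)+p(x).
\end{equation}
Applied to $g_0$ on the half-plane $\Re s>\sigma$, it also yields
\begin{equation}\label{L1}
\int_t^{t+1}\bigl|\log|c(\sigma+iy)|\bigr|\,dy\ll\ell(t)+p(0),\qquad0\le\sigma\le R.
\end{equation}
By (E1), the last bound persists for $\sigma>R$.

\emph{Step 2.} We prove \eqref{divisor}. We may assume that we are in case (II). The function $c$ is the quotient of $\Phi$ by the shifted factors. Proposition \ref{prop-key} and the bound \eqref{divisor} for $b$ give, for $x\ge-1/4$,
\begin{equation}\label{recursion}
\#\{\text{poles of $c$ with }\Re\rho>x,\ |\Im\rho-t|\le1\}\ll\ell(t)+Z(x+1,t),
\end{equation}
where poles are counted with multiplicity. Taking $t=0$ and using \eqref{jensen}, we get
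\[
p(x)\ll\ell(0)+p(x+\tfrac78),\qquad x\ge0.
\]
After a bounded number of steps this gives $p(0)\ll\ell(0)$. Now \eqref{jensen} bounds the zeros with $\Re\rho>1/8$, and \eqref{recursion} bounds the poles with $\Re\rho>-1/4$.

By (E2), the function $\gamma(s)=c(s)\ov{c(-\bar s)}$ has a sparse divisor and satisfies \eqref{loc-logder}. Up to a sparse multiset, the remaining zeros and poles of $c$ are therefore reflections of poles and zeros that we have already counted. This proves \eqref{divisor}.

\emph{Step 3.} In both cases we now know that $p(0)\ll\ell(0)$. Let $\mathcal B$ be the box $|\Re s|\le R_1+2$, $|\Im s-t|\le3$. On the imaginary axis, $\log|\gamma|=2\log|c|$. So \eqref{L1} with $\sigma=0$, together with \eqref{loc-logder}, shows that $\log|\gamma|$ has norm $O(\ell(t))$ in $L^1(\mathcal B)$. By \eqref{L1} and reflection, the same holds for $\log|c|$. By \eqref{divisor}, it then holds for the harmonic function
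\[
\log|c(s)|-\sum_{\rho\in\mathcal B}\ord_\rho(c)\log|s-\rho|.
\]
Hence the gradient of this function is $O(\ell(t))$ on the segment in \eqref{var}. Finally, the integral of $|\Re(s-\rho)^{-1}|$ over any vertical line is at most $\pi$. This proves \eqref{var}.
\end{proof}

\begin{cor}\label{cor-n}
Let $G$ be standard, let $M$ be a Levi subgroup and let $\alpha\in\Sigma_M$. The following hold uniformly for $\pi$ in a family.
\begin{enumerate}
\item If $\pi$ is cuspidal, then $n_\alpha(\pi,s)$ has $O(\ell_\pi(0))$ poles, with multiplicity, in any fixed real interval.
\item $\int_t^{t+1}|n_\alpha'(\pi,iy)|\,dy\ll\ell_\pi(t)$ for all $t\in\R$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from \eqref{divisor} and (E2).

On the imaginary axis $|n_\alpha|=1$, and so $|n_\alpha'|=|\Re(n_\alpha'/n_\alpha)|$ there. In view of \eqref{loc-logder}, it remains to prove \eqref{var} with $\sigma=0$ for discrete $\pi$. By Langlands' construction of the discrete spectrum (\cite[V.3, VI.1]{MW}; see \cite[\S7]{Mu3}), $\pi$ is a subquotient of a representation induced from a cuspidal $\pi_1$ on a Levi subgroup $M_1\subset M$, at a bounded real parameter. The representations $\pi_1$ again form a family, and $\lambda_{\pi_1}=\lambda_\pi+O(1)$. By the Gindikin--Karpelevich formula, $c_\alpha(\pi,s)$ is a product of functions $c_\beta(\pi_1,x_\beta s+y_\beta)$ with $\beta\in\Sigma_{M_1}$. Here the $x_\beta>0$ are fixed, and the $y_\beta$ are real and bounded. Now apply \eqref{var} to each factor.
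\end{proof}

\section{The residual spectrum and the trace formula}\label{sec-tf}

\begin{prop}\label{prop-tf}
Let $G$ be a reductive group over $F$ for which the two conclusions of Corollary \ref{cor-n} hold. Then $\Res_{F/\Q}G$ has properties $(R)$ and $(H_{\kappa_0})$.
\end{prop}

\begin{proof}
This is M\"uller's argument, in which we keep track of the exponents. The statements (a)--(c) below are established in \cite{Mu3} without using property (L).

Fix $\nu$ and a neat open compact subgroup $K_f$. For $P=MN$ and $\pi\in\Pi_{\di}(M(\A))$, let $d(\pi)$ be the dimension of the space of $K_f$-invariant vectors of type $\nu$ in the representation induced from the $\pi$-isotypic part of the discrete spectrum. The $\pi$ with $d(\pi)\ne0$ form a family. Let $n_M$ be the dimension of the symmetric space of $M(F_\infty)^1$. Then
\begin{equation}\label{dims}
n=n_M+\dim\af_M^G+\dim N(F_\infty).
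\end{equation}

(a) (\cite[\S7]{Mu3}, following \cite{Mu1}.) The residual eigensections attached to a cuspidal datum $(M,\pi)$ are iterated residues at real points of a fixed ball. Their eigenvalues are $-\lambda_\pi+O(1)$. Their number is $O((1+m)^Cd(\pi))$, where $m$ is the total number of poles of the functions $n_\alpha(\pi,s)$, $\alpha\in\Sigma_M$, in a fixed real interval.

By Corollary \ref{cor-n}(1) and Donnelly's bound for $M$, a proper Levi subgroup $M$ thus contributes $O(1+\lambda^{n_M/2+\eps})$ to the residual counting function. By \eqref{dims}, $n_M\le n-1-u$. This proves $(R)$. The same argument, applied to each Levi subgroup, gives
\begin{equation}\label{disc-M}
\sum_{\pi\in\Pi_{\di}(M(\A)),\ |\lambda_\pi|\le\lambda}d(\pi)\ll1+\lambda^{n_M/2}.
\end{equation}

(b) (\cite[\S8 and Proposition 6.2]{Mu3}, based on \cite{FLM}.) Let $\phi_t^\nu$ be the product of the trace of the heat kernel and the normalized characteristic function of $K_f$. The spectral side of Arthur's trace formula at $\phi_t^\nu$ is the trace of $e^{-t\Delta_\nu}$ on the discrete spectrum, plus terms attached to the proper Levi subgroups $M$. Each of these terms is bounded by a finite sum of constant multiples of expressions
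\[
\sum_{\pi\in\Pi_{\di}(M(\A))}d(\pi)e^{t\lambda_\pi}\prod_{j=1}^m\Bigl(t^{-1/2}+\int_\R|n'_{\beta_j}(\pi,iy)|e^{-cty^2}dy\Bigr),
\]
where $m\le\dim\af_M^G$, $\beta_j\in\Sigma_M$ and $c>0$. The summand $t^{-1/2}$ accounts for the normalized local operators.

By Corollary \ref{cor-n}(2), \eqref{disc-M} and \eqref{dims}, these expressions are
\[
O(t^{-(n_M+m)/2-\eps})=O(t^{-(n-u)/2-\eps}).
\]

(c) (\cite[\S9]{Mu3}, \cite[Proposition 7.2]{MM}.) The geometric side is the volume of the adelic locally symmetric space times $h_t^\nu(1)$, plus finitely many terms $O(t^{-n/2+d/4-\eps})$. Here $d$ is the real dimension of the conjugacy class in $G(F_\infty)$ of a rational unipotent element different from $1$.

Such a class has dimension at least $2$. It has dimension at least $4$ unless some factor is $\SL(2)/\Q$. So $d\ge2\kappa_0$.

Let $\Gamma_i\bs\tX$ be the components of the adelic space, with $\Gamma_1=G(F)\cap K_f$. Since $u\ge\kappa_0$, the trace formula and $(R)$ give
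\[
\sum_i\vol(\Gamma_i\bs\tX)\,\delta_{\Gamma_i}(t,\nu)=O(t^{\kappa_0/2-\eps}).
\]
By \eqref{lower}, each summand satisfies this bound. Every congruence subgroup contains such a $\Gamma_1$ with finite index, and the bounds pass to it as in the proof of Lemma \ref{lem-red}.
\end{proof}

\section{Hecke operators and fields of large degree}\label{sec-hecke}

Let $H$ be a simply connected, absolutely almost simple, isotropic group over a number field $F$ of degree $d$, and let $G=\Res_{F/\Q}H$. Then $G(\R)=\prod_{v|\infty}H(F_v)$ is connected, and $\tX=\prod_v\tX_v$ is a product of at least $d/2$ irreducible symmetric spaces of non-compact type.

\begin{prop}\label{prop-degree}
There is $c>0$, depending only on the absolute root system of $H$, such that $G$ has property $(H_\kappa)$ with $\kappa=\min(\kappa_0,cd)$.
\end{prop}

Implied constants may depend on $F$. What matters is that the \emph{exponents} $\eta$ and $A_1$ below depend only on the root system.

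\subsection{Two archimedean lemmas}
Fix a real even Schwartz function $\psi$ with $\psi\ge1$ on $[-1,1]$ and with compactly supported Fourier transform. For $T\ge2$ put $\Psi_T=\psi(\sqrt{\Delta_\nu}/T)$. The first lemma replaces, for arbitrary $\nu$, the decay estimates for spherical functions of Blomer--Pohl and Matz--Templier (see \cite[\S2]{FM}).

\begin{lem}\label{lem-decay}
Let $B$ be a bounded operator on $L^2(\tX,E_\nu)$ that commutes with $G(\R)$ and with $\Delta_\nu$. Then the kernel $b$ of $B\Psi_T^2$ satisfies
\[
\|b(x,y)\|\ll\|B\|\,T^n\prod_{v|\infty}(1+T\dist(x_v,y_v))^{-1/2}.
\]
\end{lem}

\begin{proof}
We may take $y=o$. Put $f=b(\cdot,o)$. By \eqref{heat}, the spectral measure of $\sqrt{\Delta_\nu}$ at $o$ gives $[0,U]$ mass $O((1+U)^n)$. Hence $\|\Delta_\nu^jf\|_2\ll_j\|B\|T^{2j+n/2}$. The elliptic estimate on the ball $B_x$ of radius $1/T$ about $x$ reads
\[
\|f(x)\|^2\ll T^n\sum_{j=0}^nT^{-4j}\|\Delta_\nu^jf\|^2_{L^2(B_x)}.
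\]
So $\sum_i\|f(x_i)\|^2\ll\|B\|^2T^{2n}$ for every $2/T$-separated set $\{x_i\}$.

The function $\|f\|$ is constant on the orbit $K_\infty x=\prod_vK_vx_v$. Each orbit $K_vx_v$ is connected. Its center of mass is the unique fixed point $o_v$, so its diameter is at least $\dist(x_v,o_v)$. Thus $K_\infty x$ contains a $2/T$-separated set with $\gg\prod_v(1+T\dist(x_v,o_v))$ elements. The lemma follows.
\end{proof}

\begin{lem}\label{lem-remez}
There is $0<\eta<1/2$, depending only on the root system, with the following property. Let $v|\infty$, let $\mathcal B_v\subset\tX_v$ be a fixed ball, and let $g$ be a non-central element of a fixed compact subset of $H(F_v)$. Then
\[
\int_{\mathcal B_v}(1+T\dist(x,gx))^{-1/2}dx\ll(T\|\Ad g-1\|)^{-\eta}.
\]
\end{lem}

\begin{proof}
Let $\theta_x$ be the Cartan involution of the real Lie algebra of $H(F_v)$ attached to $x$. Put $\Theta(x)=[\Ad g,\theta_x]$. Since $\Ad(g)\theta_x\Ad(g)^{-1}=\theta_{gx}$, we have $\|\Theta(x)\|\ll\dist(x,gx)$.

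An endomorphism that commutes with all $\theta_x$, $x\in\mathcal B_v$, commutes with the connected adjoint group and with a Cartan involution. It is therefore a real scalar. So $\sup_{\mathcal B_v}\|\Theta\|\gg\delta$, where $\delta=\min_{z\in\R}\|\Ad g-z\|$. As $\Ad g$ preserves the bracket, the minimizing $z$ satisfies $z^2-z=O(\delta)$. As $\det\Ad g=1$, $z$ is not close to $0$ when $\delta$ is small. Hence $\delta\gg\|\Ad g-1\|$.

In Iwasawa coordinates, the entries of $\Theta$ are polynomials divided by a fixed monomial in the torus coordinates. Their degrees are bounded in terms of the root system. The Remez inequality \cite{BG} now gives
\[
\vol\{x\in\mathcal B_v\colon\dist(x,gx)\le\epsilon\}\ll(\epsilon/\|\Ad g-1\|)^\eta,
\]
where $\eta$ depends only on these degrees. We may assume that $\eta<1/2$. Summing over $\epsilon=2^j/T$ completes the proof.
\end{proof}

\subsection{The amplifier}
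We may assume that $\Gamma=H(F)\cap K_f$, where $K_f=\prod K_v$ is neat and is normal in an admissible maximal compact subgroup. We give $K_f$ volume one. By strong approximation, $\Gamma\bs G(\R)=H(F)\bs H(\A)/K_f$. We write $\lesssim$ for an inequality that holds up to a constant and a power of $\log T$. Let $Q=T^{cd}$, with $c$ to be chosen later.

Let $\mathcal P$ be the set of principal prime ideals $\pf$ of degree one and of norm in $[Q,2Q]$ at which $H$ is split and $K_\pf$ is hyperspecial. By Chebotarev's theorem, $|\mathcal P|\gg Q/\log Q$ for large $T$. By the unit theorem we can choose generators $z_\pf$ with $|\log|z_\pf|_v|\ll\log T$ for all $v|\infty$.

Let $\mathfrak b\oplus\af$ be a maximally split Cartan subalgebra of the Lie algebra of $G(\R)$, with $\af$ containing the Lie algebra of the split part of the center of the minimal Levi subgroup. Put $\hf=i\mathfrak b\oplus\af$, and let $W$ be the complex Weyl group. Infinitesimal characters are $W$-orbits of elements $\Lambda\in\hf_\C^*$. For irreducible unitary $\Pi_\infty$ with $(\Pi_\infty\otimes V_\nu)^{K_\infty}\ne0$, we have $|\Re\Lambda|\le C_0$. This follows from the Langlands classification and the boundedness of unitary matrix coefficients \cite[IV.5]{BW}. If the eigenvalue of $\Delta_\nu$ is at most $T^2$, then also $|\Im\Lambda|\le C_0T$, after enlarging $C_0$.

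For a proper standard parabolic subgroup $P=MN$ of $H$, let $\mu$ be the sum of the coroots of the absolute roots in $N$. It is a non-trivial $F$-rational cocharacter of the center of $M$. By Langlands' spectral decomposition, the orthogonal complement of the cusp forms is a direct integral of irreducible unitary representations $\Pi$. Each $\Pi$ is a subquotient of a representation induced from a cuspidal, possibly non-unitary, representation of some such $M(\A)$. Composing the central character of the latter with $\mu$ gives a Hecke quasi-character $\omega$.

Let $\omega_0$ be the restriction of $\omega$ to the maximal compact subgroup of $\A^\times$. For the $\Pi$ that contribute to $L^2(X,E_\nu)$, there are only finitely many possibilities for $\omega_0$, by Frobenius reciprocity. Choose one representative for each class of cuspidal data. This splits the non-cuspidal part of $L^2(X,E_\nu)$ into finitely many orthogonal pieces, on each of which $(M,\omega_0)$ is constant. We fix one piece and denote its spectral function by $e^\flat(x,T)$.

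Regard $\mu$ as a character of the dual torus $\widehat T$. For $\Pi$ in our piece, the identity $\omega(z_\pf)=1$ reads
\begin{equation}\label{relation}
\mu(t_\pf)=\zeta_\pf\,e^{-\langle\Lambda,Y_\pf\rangle},\qquad\pf\in\mathcal P.
\end{equation}
Here $t_\pf\in\widehat T$ represents the Satake parameter of $\Pi_\pf$, and $\Lambda$ is a representative of the infinitesimal character that is independent of $\pf$. The vector $Y_\pf\in\af$ is the logarithm of the image under $\mu$ of the positive part of $z_\pf\in F_\infty^\times$, so $|Y_\pf|\ll\log T$. The number $\zeta_\pf$ has modulus one and depends only on $\omega_0$ and $z_\pf$. This is the relation that underlies \cite{LV} and \cite{FL2}.

Let $\widehat T^1$ be the maximal compact subgroup of $\widehat T$. We quote \cite[Proposition 3.4]{FL2}, which applies because $H(F_\pf)$ is a Chevalley group over $\Q_p$. For every non-empty Weyl-invariant open set $U\subset\widehat T^1$ there are constants $a,b>0$, and for every $p$ there is a self-adjoint element $\tau$ of the spherical Hecke algebra, such that:
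\begin{itemize}
\item $\tau(1)=0$, $\|\tau\|_2\le b$, and $\tau$ is supported where $\|g\|_p\le p^a$;
\item $\tau$ acts by a scalar $\ge1$ on every unramified unitary representation whose Satake parameter is not in $U$.
\end{itemize}

For every $\xi$ of modulus one there is a point of $\widehat T^1$ at which no Weyl conjugate of $\mu$ takes the value $\xi$. By compactness there are $\eta_0>0$ and finitely many sets $U$ as above such that, for each $\xi$, one of them satisfies $|\mu-\xi|>\eta_0$ on $U$. Up to conjugacy, the root system admits only finitely many $\mu$. So these sets can be chosen in terms of the root system alone.

Let $\mathcal N$ be a maximal $\epsilon_1/\log T$-separated subset of $\{|\Re\Lambda|\le C_0,\ |\Im\Lambda|\le C_0T\}$, where $\epsilon_1>0$ is small. For $\beta\in\mathcal N$, let $\tau_{\beta,\pf}$ be the Hecke operator at $\pf$ whose set $U$ is attached to $\xi=\zeta_\pf e^{-i\Im\langle\beta,Y_\pf\rangle}$. Put
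\[
A_\beta=|\mathcal P|^{-1}\sum_{\pf\in\mathcal P}\tau_{\beta,\pf}.
\]
If $|\Lambda-\beta|\le\epsilon_1/\log T$, then \eqref{relation} shows that no $t_\pf$ lies in the corresponding set $U$. So $A_\beta$ acts on $\Pi$ by a scalar $\ge1$. As functions on $H(\A_f)$, the summands of $A_\beta$ have disjoint supports. Hence $\|A_\beta\|_2^2\lesssim Q^{-1}$.

Let $g$ be the Fourier--Laplace transform of a function in $C_c^\infty(\hf)$, with $g(0)=1$. Put
\[
m_\beta(\Lambda)=1-\prod_{w\in W}\bigl(1-g(w\Lambda-\beta)\bigr).
\]
This is the transform of a $W$-invariant smooth function supported in a fixed ball, and $m_\beta(\beta)=1$. On the tube $|\Re\Lambda|\le C_0$, its gradient is bounded and $|m_\beta(\Lambda)|\ll\sum_w|g(w\Lambda-\beta)|$. Thus on this tube
\begin{equation}\label{mult}
|m_\beta(\Lambda)|\ge\tfrac12\ \text{ if }|\Lambda-\beta|\le\epsilon_1/\log T,\qquad\sum_{\beta\in\mathcal N}|m_\beta(\Lambda)|^2\lesssim1.
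\end{equation}

We now use Arthur's multiplier theorem \cite[Theorem III.4.2]{Ar}. Let $f\in C_c^\infty(G(\R))$ be $K_\infty$-finite, and let $m$ be the transform of a compactly supported $W$-invariant distribution on $\hf$. Then there is a $K_\infty$-finite $f_m\in C_c^\infty(G(\R))$ with $\Pi_\infty(f_m)=m(\Lambda)\Pi_\infty(f)$ for all irreducible $\Pi_\infty$. The radius of its support is at most the sum of the two given radii. Applied to the kernel of $\Psi_T$, this gives kernels $k_\beta$, supported in a fixed ball, which act by $m_\beta(\Lambda)\Psi_T$.

Put $\mathcal R=\sum_\beta(k_\beta\otimes A_\beta)^*(k_\beta\otimes A_\beta)$. This operator on $L^2(X,E_\nu)$ is non-negative and respects the spectral decomposition. It is at least $1/4$ on the part of our piece where $\Delta_\nu\le T^2$. Comparing kernels on the diagonal, we get for $x\in G(\R)$
\begin{equation}\label{amp}
e^\flat(x,T)\le4\sum_{\gamma\in H(F)}\tr q(x^{-1}\gamma x),\qquad
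q=\sum_\beta(k_\beta^**k_\beta)\otimes(A_\beta^**A_\beta).
\end{equation}

Fix $g_f\in H(\A_f)$. We have $|(A_\beta^**A_\beta)(g_f)|\le\|A_\beta\|_2^2$. By \eqref{mult} and the Plancherel decomposition of $L^2(G(\R))$, the function $q(\cdot,g_f)$ is the kernel of an operator $B\Psi_T^2$ on $\tX$ with $\|B\|\lesssim Q^{-1}$. Lemma \ref{lem-decay} gives
\begin{equation}\label{q-bound}
\|q(x^{-1}\gamma x)\|\lesssim Q^{-1}T^n\prod_{v|\infty}\bigl(1+T\dist(x_vo_v,\gamma x_vo_v)\bigr)^{-1/2}.
\end{equation}

\subsection{Proof of Proposition \ref{prop-degree}}
We claim that for $L=O(\log T)$
\begin{equation}\label{goal}
\int_{X(L)}e^\flat(x,T)\,dx\lesssim T^nQ^{-1}+T^{n-\kappa_0}.
\end{equation}
This implies the proposition. Indeed, take $T=t^{-1/2-\eps}$. By \eqref{local-heat}, the spectrum above $T^2$ contributes $O(1)$ to the integral in \eqref{defect}. The rest of that integral is bounded by the sum of \eqref{goal} over the pieces.

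Let $X'$ be the image of the parts of the sets $g_j\mathfrak S$ where $a^{2\rho}\le Q^2$. Its complement has volume $O(Q^{-1})$. Since $e^\flat(x,T)\ll K_{1/T^2}(x)$, \eqref{local-heat} shows that the integral over $X(L)\setminus X'$ satisfies \eqref{goal}. On $X'$ we use \eqref{amp}. By \eqref{q-bound}, the finitely many central $\gamma$ contribute $\lesssim T^nQ^{-1}$.

It remains to treat the non-central $\gamma$. Cover $X'$ by $\lesssim1$ sets $g_ja\mathcal B$, where $\mathcal B=\prod_v\mathcal B_v$ is a fixed product of balls, $a\cdot o\in\mathfrak S$ and $a^{2\rho}\le Q^2$. Fix one of them. Fix also an $F$-basis of the Lie algebra of $H$ that consists of weight vectors for the maximal $F$-split torus.

The function $A_\beta^**A_\beta$ is a sum of terms that involve at most two primes each. So there is $A_1$, depending only on the root system, with the following two properties. First, the support of $q$ at the finite places consists of $O(Q^{A_1})$ cosets $gK_f$. Second, for $\gamma$ in this support, every matrix entry $y$ of $\Ad(g_j^{-1}\gamma g_j)-1$ satisfies $\prod_{v<\infty}|y|_v\ll Q^{A_1}$.

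The rational points of a coset $gK_f$ form at most one coset of $\Gamma$, and the archimedean support of $q$ is bounded. By \eqref{count1}, only $O(Q^{A_1+2})$ elements $\gamma$ contribute. For each of them, $g=a^{-1}g_j^{-1}\gamma g_ja$ lies in a fixed compact subset of $G(\R)$.

If $\gamma$ is not central, some entry $y\in F$ is non-zero. The product formula gives $\prod_{v|\infty}|y|_v\gg Q^{-A_1}$. Every root $\alpha$ of $A_0$ has multiplicity at least $d$, so $a^{\pm\alpha}\ll Q^{2/d}$. Conjugation by $a$ therefore multiplies $y$ by a real number $\gg Q^{-4/d}$. Since the norms $\|\Ad g_v-1\|$ are bounded, we obtain
\[
\prod_{v|\infty}\|\Ad g_v-1\|\gg\prod_{v|\infty}\|\Ad g_v-1\|^{[F_v:\R]}\gg Q^{-A_1-4}.
\]
There are at least $d/2$ archimedean places. By \eqref{q-bound} and Lemma \ref{lem-remez}, the non-central elements contribute
\[
\lesssim Q^{-1}T^n\cdot Q^{A_1+2}\cdot\bigl(T^{-d/2}Q^{A_1+4}\bigr)^\eta\le Q^{-1}T^n\cdot Q^{2A_1+4}\,T^{-\eta d/2}.
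\]
We choose $c=\eta/(4A_1+8)$. Then $Q^{2A_1+4}=T^{\eta d/2}$, and \eqref{goal} follows. \qed

\section{Proof of the main theorem}\label{sec-proof}

Let $H_i/F_i$ be an isotropic factor of $G$, and put $G_i=\Res_{F_i/\Q}H_i$. Let $\kappa_i$ be the value of $\kappa_0$ for $G_i$.

Suppose that $H_i$ is of type $A$, $B$, $C$ or non-trialitarian $D$. Then it is the derived group of a standard group. By Corollary \ref{cor-n}, Proposition \ref{prop-tf} and Lemma \ref{lem-red}(2), $G_i$ has properties $(H_{\kappa_i})$ and $(R)$.

For any group with property (L), the two conclusions of Corollary \ref{cor-n} hold by \cite[Corollary 5.2]{Mu3} and \cite[Proposition 3.8]{FL1}. So Proposition \ref{prop-tf} applies to it. Together with Proposition \ref{prop-taub}, this justifies the remark on property (L) in the introduction. An isotropic group of type $G_2$ is split, and it has property (L) by \cite[Theorem 3.11]{FL1}. Hence $G_i$ has properties $(H_{\kappa_i})$ and $(R)$ in this case too. Theorem \ref{main-res} now follows from Lemma \ref{lem-red}(1).

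Let $c_*$ be the minimum of $1$ and the constants $c$ of Proposition \ref{prop-degree} for the root systems $D_4$, $F_4$, $E_6$, $E_7$ and $E_8$. Put
\[
d_0=2/c_*,\qquad\delta_0=c_*/3.
\]
If $H_i$ is exceptional, then $G_i$ has property $(H_{c_*})$, and it has property $(H_2)$ when $[F_i:\Q]\ge d_0$. By Lemma \ref{lem-red}(1), every $G$ has property $(H_{c_*})$. Under the assumption of Theorem \ref{main}(1), $G$ has property $(H_{\kappa_0})$. Proposition \ref{prop-taub} with $\lambda=T^2$ gives both parts of Theorem \ref{main}.

Finally, an almost $\Q$-simple group has a single factor. If this factor is $\SL(2)/\Q$, or is exceptional over a field of degree less than $d_0$, then $n\le\dim G<248\,d_0$. This proves Corollary \ref{cor-main} with $n_0=248\,d_0$. \qed

\end{document}
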